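# Dynamic stabilization of the Rayleigh–Taylor instability for ideal fluids with a moving contact line

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider two ideal fluids in a closed container, in dimension two or three, with the heavier fluid on top. Surface tension acts on the interface, and the only dissipation is the friction of the contact line. We prove that for every Bond number there are smooth periodic vertical motions of the container under which the flat interface is nonlinearly exponentially stable. No feedback is used. Near the critical Bond number a small sinusoidal vibration is enough.

## 1. Introduction

This paper is about a heavy ideal fluid lying above a lighter one in a container which is moved up and down. The container is the cylinder $\Sigma\times(-h_-,h_+)$. Its cross-section $\Sigma\subset\mathbb R^d$, $d\in\{1,2\}$, is a bounded interval or a bounded smooth domain whose outward normal $\nu$ satisfies $x\cdot\nu>0$. Every smooth convex cross-section is allowed, after a shift of the origin.

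The container has a prescribed height $b(t)$, and we work in the frame attached to it. The interface is the graph $y=\eta(t,x)$, with $\int_\Sigma\eta=0$. The fluids above and below it occupy domains $\Omega_\pm(t)$ and have densities $\rho_+>\rho_-\ge0$. We put $[\rho]=\rho_+-\rho_-$. Both flows are incompressible, inviscid and irrotational, with potentials $\Phi_\pm$ and pressures
$$P_\pm=-\rho_\pm\Big(\partial_t\Phi_\pm+\tfrac12|\nabla\Phi_\pm|^2+(g+b'')y\Big)+c_\pm(t).$$
If $\rho_-=0$, the lower fluid is absent and $P_-=c_-(t)$.

The interface meets the wall along a moving contact line. There we impose the law of Ren and E [19], whose linearization is Hocking's condition [12]:
$$\beta v_c=\sigma(\cos\theta_s-\cos\theta).$$
Here $\sigma>0$ is the surface tension, $\beta>0$ is a friction coefficient, $v_c$ is the normal speed of the line and $\theta$ is the contact angle. We take the static angle $\theta_s=\pi/2$, so that the flat interface is an equilibrium for every $b$. The problem reads
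$$\text{(RT)}\qquad\begin{cases}
\Delta\Phi_\pm=0\ \text{ in }\Omega_\pm(t),\qquad \partial_n\Phi_\pm=0&\text{on the walls},\\[1mm]
\partial_t\eta=\partial_y\Phi_\pm-\nabla\eta\cdot\nabla_x\Phi_\pm&\text{on }y=\eta,\\[1mm]
P_--P_+=-\sigma\operatorname{div}\dfrac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}}+p&\text{on }y=\eta,\\[3mm]
\dfrac{\beta\,\partial_t\eta}{\sqrt{1+|\nabla_\tau\eta|^2}}=-\dfrac{\sigma\,\partial_\nu\eta}{\sqrt{1+|\nabla\eta|^2}}&\text{on }\partial\Sigma .
\end{cases}$$
The gradient $\nabla_\tau$ is taken along $\partial\Sigma$ and vanishes if $d=1$. The pressure $p(t,x)$ represents a possible external disturbance.

Let $\mu_1$ be the first positive Neumann eigenvalue of $\Sigma$. When $b=0$, the flat interface has a growing mode as soon as the Bond number $g[\rho]/(\sigma\mu_1)$ exceeds one, whatever the value of $\beta$ (Remark 6.3). This is the Rayleigh–Taylor instability. The problem of dynamic stabilization is to remove it by a periodic choice of $b$.

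We first recall what is known about this problem. Wolf [21] stabilized an inverted viscous liquid by sinusoidal vibration and derived a criterion of Kapitza type. He also observed the main obstacle: at lower viscosity, the vibration excites short waves by parametric resonance. For an ideal fluid these resonances are described by the Mathieu equations of Benjamin and Ursell [4]. The linear theory of Troyon and Gruber [20] uses both viscosity and surface tension to suppress them. Piriz et al. [18] studied periodic sequences of impulses in an approximate linear model. See also the experiments in [3] and the recent Floquet analysis in a cylinder in [5]. On the rigorous nonlinear side, Altizio, Tice, Wu and Yasuda [2] proved the stability of a vibrated viscous layer, with gravity acting in the stable direction. We know of no nonlinear theorem on dynamic stabilization for the Euler equations.

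We next recall some results on contact lines. For one ideal fluid in two dimensions, Ming and Wang obtained a priori estimates for small contact angles [15] and local well-posedness for acute angles [16]. For viscous fluids, the stability of capillary equilibria was studied by Guo and Tice [10] and by Guo, Tice and Yang [11]. For water waves damped by a feedback pressure, Alazard [1] and Ding and Zhao [6] proved energy decay on time intervals where a regular solution exists and obeys suitable bounds.

Our proof rests on three facts.

1. In free fall, contact line friction damps all linear modes at a uniform exponential rate. This follows from a Rellich multiplier, of the kind used in [13] and, for water waves, in [1].
2. An adverse acceleration of size $\Lambda$ produces growth at a rate at most $C\Lambda^{3/4}$. Since $3/4<1$, a short strong rebound can return the container to its starting point and cost less than what the fall has gained.
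3. In flattened coordinates the system has a constant symplectic form, and its linearization about a nearby state is symmetric up to a small boundary term. The energy and multiplier estimates therefore survive the quasilinear terms, although the contact angle may cross $\pi/2$ and the velocity is not known to be Lipschitz.

As in [10], we commute the equations only with time derivatives and recover spatial regularity from elliptic estimates.

To state the results, write $w=(\eta,\phi)$, where $\phi$ is the potential in flattened coordinates. We measure $w$ in a Banach space $X\subset C^{2,1/4}\times C^{1,3/4}$ defined in Section 2. Data $w_0,\dots,w_{k+4}\in X$ are called *compatible* if the polynomial $\sum_j t^jw_j/j!$ solves (RT) with $p=0$, in the form (3.2) below, up to an error $O(t^{k+4})$.

**Definition 1.1.** A smooth periodic function $b$ is *stabilizing* if, for each integer $k\ge6$, there are $\varepsilon_0,\gamma,C>0$ with the following two properties.

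(a) For compatible data with $\sum_j\|w_j\|_X=\varepsilon\le\varepsilon_0$, (RT) with $p=0$ has a solution $w\in H^{k-1}(0,\infty;X)$ such that $\partial_t^jw(0)=w_j$ for $j\le k-2$ and
$$\sum_{j\le k-3}\|\partial_t^jw(t)\|_X\le C\varepsilon e^{-\gamma t}.$$
Any solution in $C^1([0,t_1];X)$ with the same $w_0,w_1$ coincides with it.

(b) Let $p\in H^{k+4}(\mathbb R;C^{1/4}(\overline\Sigma))$ have norm $\varepsilon\le\varepsilon_0$ and be supported in $t_1\le t\le t_2$. Then (RT) has a solution $w\in H^{k-1}(\mathbb R;X)$ which vanishes for $t\le t_1$ and satisfies
$$\sum_{j\le k-3}\|\partial_t^jw(t)\|_X\le C\varepsilon\min\{1,e^{-\gamma(t-t_2)}\}.$$

Part (b) involves no compatibility condition. Applied with a larger $k$, it also produces compatible data for (a).

**Theorem 1.2.** *There is $c_*>0$, depending only on $\Sigma,h_\pm,\rho_\pm,\sigma,\beta$, with the following property. Let $g>0$ be arbitrary, and let $a$ be a smooth $1$-periodic function such that*
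$$\int_0^1a\,ds=1,\qquad (g[\rho])^{3/4}\int_0^1|a|^{3/4}\,ds<c_*.\tag{1.1}$$
*Then, for all sufficiently large $T$, the $T$-periodic motion given by $g+b''(t)=g\,a(t/T)$ is stabilizing. In particular, stabilizing motions exist for every Bond number and every $\beta>0$.*

The last assertion follows from Hölder's inequality. If $a\ge0$ has mean one and is supported in an interval of length $\ell$ in each period, then $\int_0^1a^{3/4}\le\ell^{1/4}$. Such a motion is a sequence of free falls and short rebounds. At no time does the effective gravity point from the light fluid to the heavy one.

The second theorem concerns the classical sinusoidal vibration. Put
$$\mathfrak m(\mu)=\frac{\rho_+\coth(h_+\sqrt\mu)+\rho_-\coth(h_-\sqrt\mu)}{\sqrt\mu},\qquad \mathfrak m_1=\mathfrak m(\mu_1).$$

**Theorem 1.3.** *Fix $\Sigma,h_\pm,\rho_\pm,\sigma,\beta$ and $\alpha\in(0,1)$. For every sufficiently large $\omega$ there is $b_*>0$ such that $b(t)=b_0\cos\omega t$ is stabilizing whenever $0<b_0<b_*$ and*
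$$\sigma\mu_1\le g[\rho]\le\sigma\mu_1+\alpha\,\frac{[\rho]^2b_0^2\omega^2}{2\mathfrak m_1}.$$

With $\alpha=1$, the upper bound is the threshold predicted by Kapitza's averaging method.

**Remark 1.4.** The friction cannot be dropped. If $\beta=0$, the linearized problem splits into Hill equations whose monodromy matrices have determinant one, so it is never exponentially stable.

**Remark 1.5.** The motions in Theorem 1.2 have a long period and an amplitude of order $gT^2$. We do not claim that a sinusoidal vibration works far from the critical Bond number. Both theorems concern small irrotational perturbations, and we have not tried to minimize the loss of time derivatives.

**Organization of the paper.** Section 2 lists the notations. Section 3 gives a variational formulation in a fixed domain, and Section 4 contains the elliptic estimates. The dissipation estimate is proved in Section 5. Section 6 shows that the motions above are linearly stable. Section 7 passes from linear to nonlinear stability and completes the proofs.

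## 2. Notations

- $R_-=\Sigma\times(-h_-,0)$ and $R_+=\Sigma\times(0,h_+)$ have coordinates $(x,z)$. Their disjoint union is $R$, and $\Gamma$ is its lateral boundary. Function spaces on $R$ are taken layer by layer. If $\rho_-=0$, we omit $R_-$.
- On $R_\pm$ we put $\rho=\rho_\pm$ and $\chi=1-|z|/h_\pm$. The flattened potential is $\phi(t,x,z)=\Phi(t,x,z+\chi\eta)$, normalized to have mean zero in each layer.
- $\varsigma(z)$ is the distance from $z$ to $\{-h_-,0,h_+\}$.
- $|\cdot|_\partial$ and $|\cdot|_\Gamma$ are the norms of $L^2(\partial\Sigma)$ and $L^2(\Gamma)$.
- $X_0$ is the space of pairs $w=(u,\varphi)\in H^1(\Sigma)\times H^1(R)$ such that $u$ and $\varphi_\pm$ have mean zero. Test functions are written $v=(\xi,\zeta)$. The inner product is
$$\langle w,v\rangle=\sigma\int_\Sigma\nabla u\cdot\nabla\xi+\int_R\rho\,\nabla\varphi\cdot\nabla\zeta .$$
- $\mathcal Dw=(u,\nabla u,\nabla\varphi)$, regarded as a function on $R$.
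- $\mathsf J\varphi$ is $\rho_-\varphi_-(\cdot,0)-\rho_+\varphi_+(\cdot,0)$ minus its mean value over $\Sigma$.
- $\mathcal Z$ is a weighted Hölder space on $R$, of the type used in [7], with norm
$$\|F\|_{\mathcal Z}=\|F\|_{C^{3/4}}+\sup_{\epsilon>0}\Big(\epsilon^{1/4}\|\nabla F\|_{L^\infty(\{\varsigma>\epsilon\})}+\epsilon^{1/2}[\nabla F]_{C^{1/4}(\{\varsigma>\epsilon\})}\Big).$$
It is a Banach algebra contained in $H^1(R)$.
- The following spaces carry their natural norms, and $\|\cdot\|_i$ is the norm of $X_i$:
$$X_1=X_0\cap(H^2\times H^2),\qquad X_2=X_1\cap(C^{1,3/4}\times C^{1,3/4}),$$
$$X=X_3=\{w\in X_0:\ u\in C^{2,1/4}(\overline\Sigma),\ \nabla\varphi\in\mathcal Z\}.$$
- $I$ is a closed time interval with left end $t_0\ge-\infty$. Terms evaluated at $t_0=-\infty$ are omitted. We write $H^jY=H^j(I;Y)$ and $L^2Y=L^2(I;Y)$. A dot denotes $\partial_t$.
- $S_n$ is convolution in $t$ with $n\varrho(nt)$, where $\varrho\in C_c^\infty(\mathbb R)$ is even and nonnegative, with integral one.
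- $G(t)=-[\rho]\,(g+b''(t))$.

## 3. Variational formulation

We combine an action of Luke's type [14] with a dissipation on the contact line, as Ming and Wang [15] did for one fluid. The sum of the kinetic and surface energies is
$$H(w)=\int_R\frac\rho2\left(\Big|\nabla_x\phi-\frac{\chi\,\partial_z\phi\,\nabla\eta}{1+\chi'\eta}\Big|^2+\frac{(\partial_z\phi)^2}{(1+\chi'\eta)^2}\right)(1+\chi'\eta)+\sigma\int_\Sigma\Big(\sqrt{1+|\nabla\eta|^2}-1\Big).$$
Distributing the second integral uniformly in $z$, we write
$$H(w)=\tfrac12\|w\|_0^2+\int_RH_3(z,\mathcal Dw).$$
The function $H_3$ is analytic in $\mathcal Dw$ near zero and has no terms of degree less than three. Its second derivative with respect to $\nabla\phi$ depends only on $(z,\eta,\nabla\eta)$.

Define $\mathsf Aw,\ \mathsf Bq,\ \mathsf Cr,\ \mathcal N_1(w)\in X_0$ by
$$\langle\mathsf Aw,v\rangle=\int_\Sigma(\xi\,\mathsf J\varphi-u\,\mathsf J\zeta)+\beta\int_{\partial\Sigma}u\xi,\qquad \langle\mathsf Bq,v\rangle=\int_{\partial\Sigma}q\xi,$$
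$$\langle\mathsf Cr,v\rangle=\int_\Sigma r\xi,\qquad\langle\mathcal N_1(w),v\rangle=\int_RH_3'(z,\mathcal Dw)\cdot\mathcal Dv .$$
Set also
$$\mathcal N_2(w)=\sigma\Big(\sqrt{1+|\nabla_\tau\eta|^2}-1\Big)\frac{\partial_\nu\eta}{\sqrt{1+|\nabla\eta|^2}}\quad\text{on }\partial\Sigma,\qquad \mathcal N=\mathcal N_1+\mathsf B\mathcal N_2,$$
and define the linearized operator
$$\mathcal Lw=\mathsf A\dot w+w+G(t)\,\mathsf Cu.\tag{3.1}$$

**Lemma 3.1.** *For small $w\in C^1(I;X)$, system (RT) is equivalent to*
$$\mathcal Lw+\mathcal N(w)=f,\qquad f=-\mathsf Cp.\tag{3.2}$$

*Proof.* Testing (3.2) with $(0,\zeta)$ gives the weak form of the first two lines of (RT). Assume that they hold, and write $[\![F]\!]=F_--F_+$ on the interface.

Vary $\eta$ by a smooth function $\xi$, keeping $\phi$ fixed. The Eulerian variation of $\Phi$ is $-\chi\xi\,\partial_y\Phi\in H^1$. By Green's formula, the kinetic energy varies by
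$$\int_\Sigma\xi\,[\![\rho(\tfrac12|\nabla\Phi|^2-\dot\eta\,\partial_y\Phi)]\!].$$
Up to a constant, $\mathsf J\dot\phi=[\![\rho(\partial_t\Phi+\dot\eta\,\partial_y\Phi)]\!]$. We add these terms and integrate the variation of the area by parts. The resulting integral over $\Sigma$ gives the third line of (RT), where the restriction $\int\xi=0$ accounts for $c_--c_+$. The integral over $\partial\Sigma$ gives
$$\beta\dot\eta+\frac{\sigma\,\partial_\nu\eta}{\sqrt{1+|\nabla\eta|^2}}+\mathcal N_2(w)=0,$$
which is the fourth line. ∎

For $r\in H^{1/2}(\Sigma)$ of mean zero, let $\mathsf Kr=(0,\varphi)$ be the element of least norm in $X_0$ with $\mathsf J\varphi=r$. The trace theorem and the definition of $\mathsf A$ give
$$\|\mathsf Kr\|_0\lesssim\|r\|_{H^{1/2}},\qquad \mathsf A\mathsf Kr=\mathsf Cr,\qquad\langle\mathsf Aw,\mathsf Kr\rangle=-\int_\Sigma ur.\tag{3.3}$$
We also write $\mathsf Kw$ for $\mathsf Ku$. This defines a compact operator on $X_0$.

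Testing $\mathsf Aw$ with $(0,\zeta)$ and then with $(\xi,0)$ shows that $\ker\mathsf A=\{u=0,\ \mathsf J\varphi=0\}$. The map $w\mapsto u$ is compact from $X_0$ to $H^{1/2}$ and vanishes on this kernel. The usual contradiction argument therefore gives, for each $\epsilon>0$,
$$\|u\|_{H^{1/2}}\le\epsilon\|w\|_0+C_\epsilon\|\mathsf Aw\|_0.\tag{3.4}$$

## 4. Elliptic estimates in the cylinder

**Lemma 4.1.** *Suppose that $w\in X_0$ satisfies, for all $v\in X_0$,*
$$\langle w,v\rangle=\int_R(F\cdot\nabla\zeta+F_0\zeta)+\int_\Sigma(E\cdot\nabla\xi+E_0\xi)+\int_{\partial\Sigma}q\xi .$$
*Then $\|w\|_i$ is bounded by the norms of the data in the following spaces:*

- *for $i=1$: $F,E\in H^1$, $\ F_0,E_0\in L^2$, $\ q\in H^{1/2}$;*
- *for $i=2$: the same, and also $F,E,q\in C^{3/4}$, $\ F_0,E_0\in L^\infty$;*
- *for $i=3$: $F\in\mathcal Z$, $\ E,q\in C^{1,1/4}$, $\ F_0,E_0\in C^{1/4}$.*

*Proof.* The equations for $u$ and $\varphi_\pm$ decouple. After adding constants to $E_0$ and $F_0$, they hold for test functions of arbitrary mean. For $u$, the three statements are the classical $H^2$, $C^{1,\alpha}$ and $C^{2,\alpha}$ estimates for the Neumann problem on a smooth compact manifold with boundary [8, 9].

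Consider one layer, of height $h$, and divide by $\rho$. Choose $\tilde\varphi$ such that $\partial_z\tilde\varphi$ equals the vertical component of $F$ on both horizontal faces. To construct it, extend the two traces to $\mathbb R^d$ and use the usual lifting by mollification. This gives $\|\tilde\varphi\|_{H^2}\lesssim\|F\|_{H^1}$ and $\|\tilde\varphi\|_{C^{1,3/4}}\lesssim\|F\|_{C^{3/4}}$.

Reflect $\varphi-\tilde\varphi$, $F_0$ and the horizontal part of $F-\nabla\tilde\varphi$ evenly across the faces. Reflect the vertical part oddly; it vanishes on the faces. These reflections preserve $H^1$ and $C^{3/4}$. We obtain a Neumann problem on the smooth manifold $\overline\Sigma\times(\mathbb R/2h\mathbb Z)$, and the cases $i=1,2$ follow.

For $i=3$, normalize the data and fix a point with $\varsigma=\epsilon$. Let $\varphi_1$ be the affine Taylor polynomial of $\varphi$ at this point. In the ball of radius $\epsilon/2$ about it, the case $i=2$ gives $\varphi-\varphi_1=O(\epsilon^{7/4})$. Moreover,
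$$\Delta(\varphi-\varphi_1)=\operatorname{div}F-F_0$$
is $O(\epsilon^{-1/4})$, with $C^{1/4}$ seminorm $O(\epsilon^{-1/2})$.

If the ball meets $\Gamma$, the Neumann datum there is $(F-\nabla\varphi_1)\cdot\nu=(\nabla\varphi-\nabla\varphi_1)\cdot\nu$. It is $O(\epsilon^{3/4})$, its gradient is $O(\epsilon^{-1/4})$, and the $C^{1/4}$ seminorm of its gradient is $O(\epsilon^{-1/2})$.

Rescale the ball to unit size and divide by $\epsilon^{7/4}$. The local $C^{2,1/4}$ estimate gives $|\nabla^2\varphi|\lesssim\epsilon^{-1/4}$ and $[\nabla^2\varphi]_{C^{1/4}}\lesssim\epsilon^{-1/2}$ in the ball of radius $\epsilon/4$. For more distant pairs of points, the first bound controls the Hölder quotient. Thus $\nabla\varphi\in\mathcal Z$. ∎

**Lemma 4.2.** *The operators $\mathsf A$ and $w\mapsto\mathsf Cu$ are bounded from $X_{i-1}$ to $X_i$ for $i=1,2,3$.*

*The map $\mathcal N$ is smooth from a ball about zero in $X$ to $X$, and $\mathcal N(0)=0$. For $\bar w$ in this ball, put $\pi=\|\bar w\|_X$ if $l=1$ and $\pi=\|v_2\|_X\cdots\|v_l\|_X$ if $l\ge2$. Then*
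$$\begin{aligned}
\|\mathcal N_1^{(l)}(\bar w)[v_1,\dots,v_l]\|_i&\le C_l\,\pi\|v_1\|_i, &&0\le i\le3,\\
\|\mathsf B\mathcal N_2^{(l)}(\bar w)[v_1,\dots,v_l]\|_i&\le C_l\,\pi\|v_1\|_i,&&1\le i\le3,\\
|\mathcal N_2^{(l)}(\bar w)[v_1,\dots,v_l]|_\partial&\le C_l\,\pi|\nabla\xi_1|_\partial ,
\end{aligned}$$
*where $\xi_1$ is the first component of $v_1$.*

*Proof.* Since $u$ has mean zero, $\int_\Sigma u\,\mathsf J\zeta=\int_R\rho\,\partial_z(\chi u\zeta)$. Hence $\mathsf Aw$ has the data
$$F=-\rho\chi u\,e_z,\qquad F_0=-\rho\chi'u,\qquad E=0,\qquad E_0=\mathsf J\varphi,\qquad q=\beta u .$$
The first assertion follows from Lemma 4.1, the trace theorem, and the embeddings $H^2(\Sigma)\subset C^{3/4}$ and $H^2(R)\subset L^\infty$. The operator $\mathsf C$ is treated in the same way.

The algebra $\mathcal Z$ contains $C^{1,1/4}(\overline\Sigma)$ and the polynomials in $z$. Thus each derivative of $H_3$ defines an analytic map from a ball of $X$ to $\mathcal Z$. The data of $\mathcal N_1^{(l)}$ are components of $M\mathcal Dv_1$, or their integrals in $z$, where $\|M\|_{\mathcal Z}\lesssim\pi$.

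Multiplication by $M$ is bounded on $L^2$, $C^{3/4}$ and $\mathcal Z$. It is also bounded on $H^1(R)$, because $\varsigma^{-1/4}\in L^2_z$ and $H^1\subset L^\infty_zL^2_x$. Integration in $z$ maps $\mathcal Z$ to $C^{1,1/4}(\overline\Sigma)$, because $\varsigma^{-1/2}\in L^1_z$. This proves the first inequality.

Finally, $\mathcal N_2^{(l)}$ is $\nabla\xi_1$ times a coefficient of size $O(\pi)$ in $C^{1,1/4}(\partial\Sigma)$. This gives the other two. ∎

## 5. The dissipation estimate

The friction controls only the velocity of the contact line. In this section we show that this is enough to control the whole energy, also for small symmetric perturbations of the operator.

For $w\in X_1$, let $w^\sharp=(u^\sharp,\varphi^\sharp)\in X_0$ be obtained by subtracting the mean values from
$$\Big(x\cdot\nabla u+\tfrac{d-1}2u,\ \ x\cdot\nabla_x\varphi+\tfrac{d+1}2\varphi\Big).$$

**Lemma 5.1.** *Let $w\in H^1X_0\cap L^2X_1$ and $\psi=\mathsf J\varphi$. Then*
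$$\begin{aligned}\langle\mathsf A\dot w+w,w^\sharp\rangle={}&\frac d{dt}\int_\Sigma u^\sharp\psi+\int_{\partial\Sigma}\dot u\,\big(\beta u^\sharp-(x\cdot\nu)\psi\big)+\frac12\|w\|_0^2+\int_R\rho|\nabla_x\varphi|^2\\&+\frac\sigma2\int_{\partial\Sigma}(x\cdot\nu)|\nabla u|^2+\frac12\int_\Gamma\rho\,(x\cdot\nu)|\nabla\varphi|^2 .\end{aligned}\tag{5.1}$$

*Proof.* Since $\dot u$ and $\psi$ have mean zero,
$$-\int_\Sigma\dot u\,\mathsf J\varphi^\sharp=-\int_\Sigma\dot u\,\big(x\cdot\nabla\psi+\tfrac{d+1}2\psi\big)=\int_\Sigma\dot u^\sharp\psi-\int_{\partial\Sigma}(x\cdot\nu)\dot u\psi .$$
This gives the first two terms. For the others, use
$$\nabla u\cdot\nabla u^\sharp=\tfrac12x\cdot\nabla|\nabla u|^2+\tfrac{d+1}2|\nabla u|^2,$$
$$\nabla\varphi\cdot\nabla\varphi^\sharp=\tfrac12x\cdot\nabla_x|\nabla\varphi|^2+\tfrac{d+1}2|\nabla\varphi|^2+|\nabla_x\varphi|^2,$$
and integrate by parts in $x$. ∎

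We call $\mathsf P(t)$ *$\delta$-admissible* if $\langle\mathsf Pw,v\rangle=\int_RM\mathcal Dw\cdot\mathcal Dv$, where $M(t,x,z)$ is symmetric and
$$|M|+|\dot M|+\varsigma^{1/4}|\nabla_xM|+|\nabla_xM_{\varphi\varphi}|\le\delta .$$
Here $M_{\varphi\varphi}$ is the block pairing $\nabla\varphi$ with $\nabla\zeta$. By the form of $H_3$, the operator $\mathcal N_1'(\bar w(t))$ is $C\delta$-admissible if $\|\bar w\|_{W^{1,\infty}(I;X)}\le\delta$. Put
$$[w]^2=\int_I\big(\|w\|_0^2+|\nabla u|_\partial^2\big)\,dt .$$

**Proposition 5.2.** *Let $\mathsf P$ be $\delta$-admissible with $\delta$ small. Let $w\in H^1X_0\cap L^2X_1$ solve*
$$\mathsf A\dot w+w+\mathsf Pw=f+\mathsf Bq+\mathsf Cr,\tag{5.2}$$
*where $r$ has mean zero. Assume that $|I|\ge1$ or $f=0$. Then $\sup_I\|w\|_0+[w]\le C\mathcal F$, where $C$ is independent of $I$ and*
$$\mathcal F=\|w(t_0)\|_0+\|f\|_{H^1X_0}+\|f\|_{L^2X_1}+\|q\|_{L^2L^2(\partial\Sigma)}+\|r\|_{L^2H^{1/2}} .$$
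*If $I=\mathbb R$, the bound for $[w]$ also holds with $S_n\mathsf PS_n$ in place of $\mathsf P$, uniformly in $n$.*

*Proof.* Let $V^2=[w]^2+\int_I|\nabla\varphi|_\Gamma^2\,dt$, which is finite.

*Step 1: the energy.* Testing (5.2) with $\mathsf Kr$ and using (3.3), we find
$$\Big|\int_\Sigma r\dot u\Big|\lesssim\|r\|_{H^{1/2}}(\|w\|_0+\|f\|_0).$$
Testing with $\dot w$ gives
$$\frac d{dt}\Big(\tfrac12\langle w+\mathsf Pw,w\rangle-\langle f,w\rangle\Big)+\beta|\dot u|_\partial^2=\tfrac12\langle\dot{\mathsf P}w,w\rangle-\langle\dot f,w\rangle+\int_{\partial\Sigma}q\dot u+\int_\Sigma r\dot u .$$
We integrate from $t_0$ and use $\sup_I\|f\|_0\lesssim\|f\|_{H^1X_0}$. The result is
$$\sup_I\|w\|_0^2+\int_I|\dot u|_\partial^2\,dt\lesssim\delta V^2+\mathcal FV+\mathcal F^2.\tag{5.3}$$

*Step 2: the multiplier.* We test (5.2) with $w^\sharp$. Put $V_0=\|w\|_0+|\nabla u|_\partial+|\nabla\varphi|_\Gamma$. Since $x\cdot\nu>0$, the last four terms of (5.1) are bounded below by $cV_0^2$.

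We have $|\int_\Sigma u^\sharp\psi|\lesssim\|w\|_0^2$ and $|u^\sharp|_\partial\lesssim V_0$. The trace inequality on the vertical segments of $\Gamma$ gives
$$|\psi|_\partial\lesssim|\varphi|_\Gamma+|\partial_z\varphi|_\Gamma+\|w\|_0\lesssim V_0 .$$
Hence the second term of (5.1) is $O(|\dot u|_\partial V_0)$.

Next, $\mathcal Dw^\sharp=x\cdot\nabla_x\mathcal Dw+O(|\mathcal Dw|+\|w\|_0)$. By the symmetry of $M$,
$$\langle\mathsf Pw,w^\sharp\rangle=\frac12\int_\Gamma(x\cdot\nu)M\mathcal Dw\cdot\mathcal Dw-\frac12\int_R(x\cdot\nabla_xM)\mathcal Dw\cdot\mathcal Dw+O(\delta\|w\|_0^2).$$
The first integral is $O(\delta V_0^2)$. In the second, the block $M_{\varphi\varphi}$ has bounded horizontal derivatives. Every other term contains a factor $u$ or $\nabla u$, which is independent of $z$. As $\varsigma^{-1/4}\in L^2_z$, the second integral is $O(\delta\|w\|_0^2)$. Therefore
$$|\langle\mathsf Pw,w^\sharp\rangle|\lesssim\delta V_0^2.\tag{5.4}$$

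The same integration by parts gives $|\langle f,w^\sharp\rangle|\lesssim\|f\|_1V_0$. The remaining sources contribute $O((|q|_\partial+\|r\|_{L^2})V_0)$. Integrating in time, we obtain
$$V^2\lesssim\sup_I\|w\|_0^2+\Big(\int_I|\dot u|_\partial^2\,dt\Big)^{1/2}V+\delta V^2+\mathcal FV .$$
Together with (5.3), this proves the estimate for small $\delta$.

*Step 3: the regularized operator.* On $\mathbb R$, the operator $S_n$ is symmetric and commutes with $\partial_t$ and with $w\mapsto w^\sharp$. It does not increase $V$. After integration over $\mathbb R$, the two quadratic terms containing $\mathsf P$ are those above, evaluated at $S_nw$. The bound for $\int r\dot u$ also holds after integration in time. There are no terms at the ends of the interval, so the proof is unchanged. ∎

## 6. Linear stability

### 6.1. The evolution operator

Since $\langle\mathsf Aw,w\rangle=\beta|u|_\partial^2\ge0$, we have $\ker\mathsf A=\ker\mathsf A^*$. Let
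$$\mathcal H=(\ker\mathsf A)^\perp=\overline{\operatorname{Ran}\mathsf A},\qquad\mathsf L=(\mathsf A|_{\mathcal H})^{-1}.$$
The operator $\mathsf L$ is densely defined and accretive. Moreover, $1+\mathsf L=(\mathsf A+1)\mathsf L$ is onto. So $e^{-t\mathsf L}$ is a contraction semigroup on $\mathcal H$ by the Lumer–Phillips theorem [17].

The range of $\mathsf K$ lies in $\mathcal H$. By (3.3), the equation $\mathcal Lw=0$ is equivalent to
$$\dot w=-(\mathsf L+G(t)\mathsf K)w\quad\text{in }\mathcal H .$$
Let $U(t,s)$ be its evolution operator. For a $T$-periodic motion, we say that **(LS)** holds if the spectral radius of $U(T,0)$ is less than one. Equivalently, $\|U(t,s)\|\le Ce^{-\gamma_1(t-s)}$ for some $\gamma_1>0$ and all $t\ge s$.

**Lemma 6.1.** *There are $\gamma_0,C_*>0$, independent of $g$ and $b$, such that $|G|\le\Lambda$ on $[s,t]$ implies*
$$\|U(t,s)\|\le C_\Lambda\exp\big((C_*\Lambda^{3/4}-\gamma_0)(t-s)\big).$$

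*Proof.* By density we consider data in $D(\mathsf L)$, which give $C^1$ solutions.

Let first $G=0$. Then $w=-\mathsf A\dot w$ is continuous with values in $X_1$. Proposition 5.2 and the monotonicity of $\|w\|_0$ give $t\|w(t)\|_0^2\le C\|w(0)\|_0^2$. Hence
$$\|e^{-t\mathsf L}\|\le Ce^{-\gamma_0t}.\tag{6.1}$$
For $\Lambda\le1$, Duhamel's formula and Gronwall's lemma give the exponent $C\Lambda-\gamma_0\le C\Lambda^{3/4}-\gamma_0$.

For $\Lambda\ge1$, testing with $\dot w$ and with $\mathsf Ku$ gives
$$\tfrac12\tfrac d{dt}\|w\|_0^2\le-G\langle w,\mathsf Ku\rangle,\qquad\tfrac12\tfrac d{dt}\|u\|_{L^2}^2=\langle w,\mathsf Ku\rangle .$$
By interpolation, $|\langle w,\mathsf Ku\rangle|\lesssim\|u\|_{L^2}^{1/2}\|w\|_0^{3/2}$. Thus $\mathcal E=\|w\|_0^2+\Lambda\|u\|_{L^2}^2$ satisfies $\dot{\mathcal E}\le C\Lambda^{3/4}\mathcal E$. The claim follows after enlarging $C_*$. ∎

### 6.2. Slow motions

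**Proposition 6.2.** *Put $c_*=\gamma_0/C_*$. If (1.1) holds, the motion in Theorem 1.2 satisfies (LS) for all large $T$.*

*Proof.* The function $b''=g(a(t/T)-1)$ has mean zero, so it defines a periodic $b$. We have $G(t)=-g[\rho]\,a(t/T)$.

Choose a partition of $[0,1]$ into intervals $I_j$ such that the numbers $\Lambda_j=g[\rho]\max_{I_j}|a|$ satisfy $\sum_j|I_j|\Lambda_j^{3/4}<c_*$. This partition does not depend on $T$. Applying Lemma 6.1 on each interval $TI_j$, we get
$$\|U(T,0)\|\le\Big(\prod_jC_{\Lambda_j}\Big)\exp\Big(T\Big(C_*\sum_j|I_j|\Lambda_j^{3/4}-\gamma_0\Big)\Big).$$
The right side tends to zero as $T\to\infty$. ∎

### 6.3. Sinusoidal motions

In this subsection all spaces are complexified, and $(\cdot,\cdot)$ is the inner product of $L^2(\Sigma)$. Put $G_0=-\sigma\mu_1$.

The equation $(\lambda+\mathsf L+G_0\mathsf K)w=\mathsf Kr$ means $\lambda\mathsf Aw+w+G_0\mathsf Cu=\mathsf Cr$. Testing with $(0,\zeta)$ determines $\varphi$ from $u$. Separation of variables gives $\mathsf J\varphi=\lambda\,\mathfrak m(-\Delta)u$, where $\Delta$ is the Neumann Laplacian. The remaining equation is $\mathfrak q_\lambda(u,\xi)=(r,\xi)$ for all $\xi\in H^1$ of mean zero, where
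$$\mathfrak q_\lambda(u,\xi)=\lambda^2(\mathfrak m(-\Delta)u,\xi)+\lambda\beta\int_{\partial\Sigma}u\bar\xi+\sigma\big((\nabla u,\nabla\xi)-\mu_1(u,\xi)\big).$$
The form $\mathfrak q_0$ is nonnegative, and its kernel is the first eigenspace.

**Remark 6.3.** For real $\lambda$, consider the form $\mathfrak q_\lambda-(g[\rho]-\sigma\mu_1)(\cdot,\cdot)$. If $g[\rho]>\sigma\mu_1$, its lowest eigenvalue is negative at $\lambda=0$ and positive for large $\lambda$. It therefore vanishes at some $\lambda>0$, and this is a growing mode for $b=0$.

**Proposition 6.4.** *The motions in Theorem 1.3 satisfy (LS).*

*Proof. Step 1: the resolvent.* We claim that a kernel element $u$ of $\mathfrak q_\lambda$ is zero if $\lambda\in i\mathbb R$ and $u|_{\partial\Sigma}=0$. Indeed, the real and imaginary parts of $e^{\lambda t}w$ are periodic or constant solutions of $\mathsf A\dot w+w+G_0\mathsf Cu=0$, and they lie in $X_1$. For each of them,
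$$G_0\int_\Sigma uu^\sharp=-\tfrac12G_0\|u\|_{L^2}^2\ge0 .$$
Then (5.1) gives $\frac d{dt}\int u^\sharp\psi+\frac12\|w\|_0^2\le0$, which forces $w=0$. In particular, no first eigenfunction vanishes identically on $\partial\Sigma$.

Now let $\operatorname{Re}\lambda\ge0$ and $\lambda\ne0$. The identity
$$\operatorname{Re}\big(\bar\lambda\,\mathfrak q_\lambda(u,u)\big)=\operatorname{Re}\lambda\,\big(|\lambda|^2(\mathfrak m(-\Delta)u,u)+\mathfrak q_0(u,u)\big)+\beta|\lambda|^2|u|_\partial^2$$
and the claim show that $\mathfrak q_\lambda$ has trivial kernel. By (6.1) and the Fredholm alternative, $\lambda+\mathsf L+G_0\mathsf K$ is invertible.

As $|\lambda|\to\infty$ in this half-plane, $(\lambda+\mathsf L)^{-1}$ is bounded and tends strongly to zero. Since $\mathsf K$ is compact, $\|(\lambda+\mathsf L)^{-1}\mathsf K\|\to0$. So the solution operator $\mathsf R(\lambda):r\mapsto u$ is continuous in $\lambda$ and uniformly bounded on $H^1$ in each region $\{\operatorname{Re}\lambda\ge0,\ |\lambda|\ge c\}$ with $c>0$.

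*Step 2: the averaged stiffness.* Let $e$ be a first eigenfunction with $\|e\|_{L^2}=1$. Put $y=\mathsf R(i\omega)e$ and $J=(y,e)$. Testing the equation for $y$ with $y$ and with $e$ gives
$$\beta\omega|y|_\partial^2\le|J|,\qquad-\omega^2\mathfrak m_1J+i\omega\beta\int_{\partial\Sigma}y\bar e=1 .$$
Hence $|\omega^2\mathfrak m_1J+1|\lesssim(\omega|J|)^{1/2}$. It follows that $\omega^2\mathfrak m_1J\to-1$ as $\omega\to\infty$, uniformly in $e$. Fix $\omega$ so large that, for all such $e$,
$$\frac{\alpha}{2\mathfrak m_1\omega^2}+\frac12\operatorname{Re}J<0.\tag{6.2}$$

*Step 3: Floquet exponents.* With $\epsilon=[\rho]b_0\omega^2$, we have
$$G=G_0-\kappa\epsilon^2+\epsilon\cos\omega t,\qquad0\le\kappa\le\frac\alpha{2\mathfrak m_1\omega^2}.$$
Suppose that (LS) fails along a sequence $\epsilon\to0$. We may assume that $\kappa$ converges.

By Duhamel's formula, $U(T,0)-e^{-T\mathsf L}$ is compact. By (6.1), $U(T,0)$ then has an eigenvalue of modulus at least one. This gives a nonzero solution with first component $e^{\lambda t}\sum_{j\in\mathbb Z}u_je^{ij\omega t}$, where $\operatorname{Re}\lambda\ge0$, $|\operatorname{Im}\lambda|\le\omega/2$ and $(u_j)\in\ell^2(H^1)$. Its coefficients satisfy
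$$\mathfrak q_{\lambda+ij\omega}(u_j,\xi)=\Big(\kappa\epsilon^2u_j-\tfrac\epsilon2(u_{j-1}+u_{j+1}),\ \xi\Big).$$
For $j\ne0$ we have $|\lambda+ij\omega|\ge\omega/2$. Step 1 gives $\|(u_j)_{j\ne0}\|_{\ell^2(H^1)}\lesssim\epsilon\|u_0\|_{H^1}$. We can thus normalize $\|u_0\|_{H^1}=1$, and then
$$u_{\pm1}=-\tfrac\epsilon2\mathsf R(\lambda\pm i\omega)u_0+O(\epsilon^2).$$

The right side of the equation for $u_0$ is $O(\epsilon^2)$, so Step 1 forces $\lambda\to0$. Since $\mathfrak q_0$ is a compact perturbation of a coercive form, a subsequence of $u_0$ converges in $H^1$ to a nonzero first eigenfunction.

Test the equation for $u_0$ with $u_0$. Using $\mathsf R(-i\omega)=\mathsf R(i\omega)^*$ and (6.2), we obtain constants $c_1,c_2>0$ such that
$$\lambda\,(c_1+o(1))=-\mathfrak q_0(u_0,u_0)-\epsilon^2(c_2+o(1)).$$
Here $c_1>0$ because the limit of $u_0$ does not vanish on $\partial\Sigma$. As $\mathfrak q_0\ge0$, it follows that $\lambda\ne0$ and $\lambda/|\lambda|\to-1$. This contradicts $\operatorname{Re}\lambda\ge0$. ∎

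## 7. A priori estimates and nonlinear stability

In view of Propositions 6.2 and 6.4, Theorems 1.2 and 1.3 follow from the next result.

**Theorem 7.1.** *Every smooth periodic motion satisfying (LS) is stabilizing.*

Throughout this section we assume (LS) and fix $k\ge6$. Constants may depend on $b$ and $k$. The interval $I$ is $\mathbb R$ or a half-line unless stated otherwise.

### 7.1. The inverse of the linearized operator

**Lemma 7.2.** *For $j\ge0$ and $w\in H^{j+1}X_0$,*
$$\|w\|_{H^jX_0}\lesssim\|\mathcal Lw\|_{H^{j+1}X_0}+\sum_{i\le j}\|\partial_t^iw(t_0)\|_0.\tag{7.1}$$
*On $I=\mathbb R$, the operator $\mathcal L$ has a right inverse $\mathcal L^{-1}$, which is bounded from $H^{j+4}X$ to $H^jX$ for every $j\ge1$.*

*Proof.* Suppose that $\mathcal Lw=f+\mathsf Cr$, and put $y=w-f$. By (3.3),
$$\mathcal Ly=\mathsf A(\mathsf Kr-\dot f-G\mathsf Kf).$$
Thus $y$ takes values in $\mathcal H$. With $\Pi$ the orthogonal projection onto $\mathcal H$,
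$$\dot y+(\mathsf L+G\mathsf K)y=\Pi(\mathsf Kr-\dot f-G\mathsf Kf).\tag{7.2}$$
Duhamel's formula and (LS) give
$$\|w\|_{L^2X_0}\lesssim\|w(t_0)\|_0+\|f\|_{H^1X_0}+\|r\|_{L^2H^{1/2}} .$$
We apply this to $\mathcal L\partial_t^iw=\partial_t^i\mathcal Lw-\mathsf C[\partial_t^i,G]u$ and obtain (7.1) by induction on $i$.

Conversely, given $f\in H^{j+4}X$, solve (7.2) with $r=0$ by Duhamel's formula from $-\infty$. Taking difference quotients in time shows that $y\in H^{j+3}\mathcal H$. Then $w=y+f$ solves $\mathcal Lw=f$. The identity $w=f-\mathsf A\dot w-G\mathsf Cu$ and Lemma 4.2 give successively $w\in H^{j+2}X_1$, $w\in H^{j+1}X_2$ and $w\in H^jX$, with the corresponding bounds. ∎

### 7.2. A priori estimates

Let $S$ be the identity or, if $I=\mathbb R$, one of the operators $S_n$.

**Proposition 7.3.** *There are $\delta,C>0$, independent of $I$ and $S$, for which the following statements hold.*

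*(i) Let $\|\bar w_0\|_{H^5X},\|\bar w_1\|_{H^5X}\le\delta$, and put $\mathsf Q=\int_0^1\mathcal N'((1-s)\bar w_0+s\bar w_1)\,ds$. If $w,f\in H^4X$ and $\mathcal Lw+S\mathsf QSw=f$, then*
$$\|w\|_{H^3X_0}+\|w\|_{L^2X}\le C\Big(\|f\|_{H^4X}+\sum_{j\le3}\|\partial_t^jw(t_0)\|_0\Big).$$

*(ii) Let $I=\mathbb R$ and $w,f\in H^{k+4}X$. If $\|w\|_{H^kX}\le\delta$ and $\mathcal Lw+S\mathcal N(Sw)=f$, then*
$$\|w\|_{H^kX}\le C\|f\|_{H^{k+4}X}.$$

*Proof.* We treat both cases together. Put $y=Sw$. In (i), let $m=3$ and $N=\mathsf Qy$. In (ii), let $m=k+3$ and $N=\mathcal N(y)$. Split $N=N_1+\mathsf BN_2$ as for $\mathcal N$, and put
$$W=[\partial_t^mw]+\|w\|_{H^{m-1}X_1},\qquad\mathcal F=\|f\|_{H^{m+1}X}+\sum_{j\le m}\|\partial_t^jw(t_0)\|_0 .$$
By the trace theorem, $\|w\|_{H^mX_0}+\|\nabla u\|_{H^mL^2(\partial\Sigma)}\lesssim W$.

*Step 1: the nonlinear terms.* For $j\le m+1$, the derivative $\partial_t^jN$ is a sum of terms, possibly integrated in a parameter, of the form
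$$\mathcal N^{(l)}(\bar w)[\partial_t^{j_1}y,\partial_t^{j_2}\bar w,\dots,\partial_t^{j_l}\bar w],\qquad j_1+\dots+j_l=j .$$
In (i), we have $j_2,\dots,j_l\le4$. In (ii), $\bar w=y$, except that $\bar w=sy$ with $0\le s\le1$ when $j=0$. There we choose $j_1$ to be the largest index, so that the others are at most $(k+4)/2\le k-1$.

In both cases Lemma 4.2 applies with $\pi\lesssim\delta$, uniformly in time. Consequently,
$$\|N\|_{H^mX_0}+\|N_2\|_{H^mL^2(\partial\Sigma)}\lesssim\delta W,\qquad\|N\|_{H^{m-i}X_i}\lesssim\delta\|w\|_{H^{m-i}X_i}\quad(i=1,2,3).\tag{7.3}$$

Write $\partial_t^mN_1=\mathsf P\,\partial_t^my+f_m$, where $\mathsf P$ is $\mathcal N_1'(y)$ in (ii) and the corresponding part of $\mathsf Q$ in (i). The operator $\mathsf P$ is $C\delta$-admissible. The terms of $f_m$ have $j_1\le m-1$, and those of $\dot f_m$ have $j_1\le m$. Hence
$$\|f_m\|_{H^1X_0}+\|f_m\|_{L^2X_1}\lesssim\delta W.\tag{7.4}$$

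*Step 2: spatial regularity.* We use $w=f-SN-\mathsf A\dot w-G\mathsf Cu$, Lemma 4.2 and (7.3). For small $\delta$,
$$\|w\|_{H^{m-i}X_i}\lesssim\|w\|_{H^{m-i+1}X_{i-1}}+\mathcal F,\qquad i=1,2,3.\tag{7.5}$$
In particular, $W\lesssim[\partial_t^mw]+\|w\|_{H^{m-1}X_0}+\mathcal F$.

*Step 3: lower derivatives.* By (7.1) and (7.3),
$$\|w\|_{H^{m-1}X_0}\lesssim\mathcal F+\delta W .$$
The equation then gives $\|\mathsf Aw\|_{H^mX_0}\lesssim\mathcal F+\delta W$. So (3.4) implies
$$\|u\|_{H^mH^{1/2}}\le C\epsilon W+C_\epsilon(\mathcal F+\delta W).$$

*Step 4: the highest derivative.* The function $\partial_t^mw$ solves (5.2), with the operator $S\mathsf PS$, the source $\partial_t^mf-Sf_m$, and
$$q=-S\partial_t^mN_2,\qquad r=-\partial_t^m(Gu).$$
Proposition 5.2, (7.3) and (7.4) give
$$[\partial_t^mw]\lesssim\mathcal F+\delta W+\|u\|_{H^mH^{1/2}} .$$
We combine the last three steps, choosing first $\epsilon$ and then $\delta$ small. This yields $W\lesssim\mathcal F$. By (7.5), also $\|w\|_{H^{m-3}X}\lesssim\mathcal F$. ∎

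### 7.3. Solutions on the whole line

**Proposition 7.4.** *If $f\in H^{k+4}(\mathbb R;X)$ is small, then $\mathcal Lw+\mathcal N(w)=f$ has a solution with $\|w\|_{H^{k-1}X}\lesssim\|f\|_{H^{k+4}X}$.*

*Proof.* Fix $n$. On the ball $\|w\|_{H^kX}<\delta$, define
$$\Psi(w)=w+\mathcal L^{-1}S_n\mathcal N(S_nw).$$
The operator $\mathcal L^{-1}S_n$ maps $L^2X$ to every $H^jX$. So $\Psi$ is smooth with values in $H^kX$, and its derivatives are bounded by constants depending on $n$.

If $\Psi'(w)v=h$, then $\mathcal Lv+S_n\mathcal N'(S_nw)S_nv=\mathcal Lh$. Proposition 7.3(i) gives $\|v\|_{L^2X}\lesssim\|h\|_{H^kX}$. Inserting this in $v=h-\mathcal L^{-1}S_n\mathcal N'(S_nw)S_nv$, we get
$$\|v\|_{H^kX}\le C_n\|h\|_{H^kX}.$$
Since $\Psi'(0)$ is the identity, the method of continuity shows that $\Psi'(w)$ is invertible throughout the ball, with inverse bounded by $C_n$.

We now solve the ordinary differential equation
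$$\frac{dw}{ds}=\Psi'(w)^{-1}\mathcal L^{-1}S_nf,\qquad w|_{s=0}=0 .$$
Its solution satisfies $\Psi(w)=s\mathcal L^{-1}S_nf$. Hence $w\in H^{k+4}X$ and $\mathcal Lw+S_n\mathcal N(S_nw)=sS_nf$. By Proposition 7.3(ii), it stays in the ball of radius $C\|f\|_{H^{k+4}X}\le\delta/2$ for $s\le1$. It therefore exists up to $s=1$. Call its final value $w_n$.

For two indices $n,n'$, we have
$$\mathcal L(w_n-w_{n'})+S_n\big(\mathcal N(S_nw_n)-\mathcal N(S_nw_{n'})\big)=(S_n-S_{n'})f+S_{n'}\mathcal N(S_{n'}w_{n'})-S_n\mathcal N(S_nw_{n'}).$$
The right side is $O(1/n+1/n')$ in $H^4X$, because $w_{n'}$ is bounded in $H^5X$ and $\|(S_n-1)v\|_{H^4X}\lesssim n^{-1}\|v\|_{H^5X}$. By Proposition 7.3(i), the sequence $(w_n)$ is Cauchy in $L^2X$. It is bounded in $H^kX$, so by interpolation in time it converges in $H^{k-1}X$. The limit is the required solution. ∎

### 7.4. Proof of Theorem 7.1

We first record two properties of the solution given by Proposition 7.4.

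*Causality.* Let $\tilde w$ be another solution on $(-\infty,t_1]$, with the same source there and with norm at most $\delta$ in $H^5X$. The difference satisfies $(\mathcal L+\mathsf Q)(w-\tilde w)=0$. Proposition 7.3(i) on this half-line gives $w=\tilde w$ for $t\le t_1$.

*Decay.* Suppose that $f=0$ for $t\ge t_2$, and put $\mathcal E(t)=\|w\|^2_{H^3(t,\infty;X_0)}$. We apply Proposition 7.3(i) on $[t,\infty)$ with $\bar w_0=0$ and $\bar w_1=w$. This gives
$$\mathcal E(t)+\|w\|^2_{L^2(t,\infty;X)}\le-C\mathcal E'(t),\qquad t\ge t_2 .$$
So $\mathcal E$ decays exponentially. Integrating the inequality over $[t-1,t]$ shows that $\|w\|_{L^2(t,\infty;X)}$ does too. We interpolate with the bound in $H^{k-1}X$ and use Sobolev's embedding in time. For some $\gamma>0$,
$$\sum_{j\le k-3}\|\partial_t^jw(t)\|_X\lesssim\|f\|_{H^{k+4}X}\min\{1,e^{-\gamma(t-t_2)}\}.\tag{7.6}$$

*Property (b).* Take $f=-\mathsf Cp$. By Lemma 4.1, its norm in $H^{k+4}X$ is $O(\varepsilon)$. Causality with $\tilde w=0$, together with (7.6), proves (b).

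*Property (a).* Let $w^a$ be the polynomial $\sum_jt^jw_j/j!$ multiplied by a fixed smooth cut-off equal to one near $t=0$. Put
$$f=\mathbf 1_{\{t<0\}}\big(\mathcal Lw^a+\mathcal N(w^a)\big).$$
By compatibility, $f\in H^{k+4}X$, and its norm is $O(\varepsilon)$. Causality shows that the solution of Proposition 7.4 equals $w^a$ for $t\le0$. It therefore takes the prescribed data. For $t\ge0$ it solves (RT) with $p=0$ and satisfies (7.6) with $t_2=0$.

It remains to prove uniqueness. Let $\tilde w\in C^1([0,t_1];X)$ be a solution with the same $w_0,w_1$. Consider an interval $[0,t]$ on which both solutions have norm at most $\delta$ in $W^{1,\infty}X$. Their difference $v=(\xi,\zeta)$ solves (5.2) with a $C\delta$-admissible $\mathsf P$ and
$$f=0,\qquad r=-G\xi,\qquad|q|_\partial\lesssim\delta|\nabla\xi|_\partial .$$
In Proposition 5.2 the term containing $q$ is absorbed by $[v]$, and we obtain
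$$\|v(t)\|_0^2\lesssim\int_0^t\|v\|_0^2\,ds .$$
Thus $v=0$ on this interval. For small $\varepsilon_0$, the norm of $w$ in $W^{1,\infty}X$ is at most $\delta/2$, so a continuity argument gives $\tilde w=w$ on $[0,t_1]$. This proves Theorem 7.1, and with it Theorems 1.2 and 1.3. ∎
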